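\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\A{{\mathbb A}}
\def\G{\Gamma}
\def\g{\gamma}
\def\s{\sigma}
\def\eps{\varepsilon}
\def\X{{\mathcal X}}
\def\E{{\mathcal E}}
\def\Sob{{\mathcal S}}
\def\sa{{\mathsf a}}
\def\prim{{\rm prim}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\tr}{tr}

\title{A prime number theorem for noncongruence cuspforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a cusp form of weight $k$ for a finite index subgroup of $SL_2(\Z)$, orthogonal to all congruence forms. We show that its Fourier coefficients satisfy $\sum_{p\le X}a(p)p^{-(k-1)/2}\ll X^{1-\delta}$ for some $\delta>0$.
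\end{abstract}

\maketitle

\section{Introduction}

Fix a subgroup $\G$ of finite index in $SL_2(\Z)$ and an integer $k\ge1$. With $e(z)=e^{2\pi iz}$ and a suitable period $w$, we write a cusp form $f\in S_k(\G)$ as
$$f(z)=\sum_{n\ge1}a(n)e(nz/w),\qquad a(n)=\lambda(n)n^{(k-1)/2}.$$
If $\G$ is a congruence subgroup, Hecke theory reduces these coefficients to their values at primes. The Euler products of newforms then give the prime number theorem $\sum_{p\le X}\lambda(p)=o(X/\log X)$.

In general $S_k(\G)=S_k(\G^c)\oplus S_k^{\prim}(\G)$, where $\G^c$ is the congruence closure of $\G$ and the \emph{primitive} part $S_k^{\prim}(\G)$ is the kernel of the trace to $\G^c$. By work of Serre, Thompson and Berger \cite{Th,Be}, the Hecke operators $T_p$ vanish on this part for almost all $p$. Much is nevertheless known about the arithmetic of its coefficients. They obey the congruences of Atkin, Swinnerton-Dyer and Scholl \cite{ASD,Sc}. When algebraic, they have unbounded denominators. Li and Long \cite{LL} proved this for one-dimensional spaces over $\Q$, and Calegari, Dimitrov and Tang \cite{CDT} proved it in general.

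Less is known about them as complex numbers. One has Selberg's bound $\lambda(n)\ll n^{3/10}$ \cite{Sel}, on which \cite{LL} relies, and the mean square bound
\begin{equation}\label{eq:ms}
\sum_{n\le X}|\lambda(n)|^2\ll X.
\end{equation}
For the sum over primes \eqref{eq:ms} gives $O(X/\sqrt{\log X})$, which exceeds the number of terms. We know of no earlier improvement. Our aim is to prove the following.

\begin{theorem}\label{thm:main}
For every $f\in S_k^{\prim}(\G)$ there is a $\delta>0$ such that
$$\sum_{p\le X}\lambda(p)\ll X^{1-\delta}\qquad\text{and}\qquad \sum_{n\le X}\mu(n)\lambda(n)\ll X^{1-\delta},$$
where $\mu$ is the M\"obius function.
\end{theorem}

For a congruence newform, such a saving would amount to a zero-free strip for its $L$-function. Adding the classical result for $S_k(\G^c)$, we obtain

\begin{cor}
Every cusp form of integral weight for every finite index subgroup of $SL_2(\Z)$ satisfies $\sum_{p\le X}\lambda(p)=o(X/\log X)$.
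\end{cor}

Theorem \ref{thm:main} applies, for instance, to all cusp forms of weight below $12$ when $\G^c=SL_2(\Z)$. It also holds for primes in a fixed progression, since twists of primitive forms are primitive \cite[Corollary 2]{LL}. Our $\delta$ is ineffective, and we prove nothing about individual $\lambda(p)$.

We use Vinogradov's method of bilinear forms, which was applied to cubic Gauss sums in \cite{HBP} and to forms of half-integral weight in \cite{DI}. Those works have twisted multiplicativity or explicit exponential sums at their disposal. Here neither is available, and we argue spectrally. The sum $\sum_n\lambda(mn)\overline{\lambda(m'n)}$ is a horocycle integral on a noncongruence curve that varies with $m$ and $m'$. The obstacle is that this curve may have small Laplace eigenvalues.

Call $\s\in(1/2,1]$ an \emph{exponent} of a Fuchsian group if $\s(1-\s)$ is an $L^2$-eigenvalue of its Laplacian. Selberg \cite{Sel} showed that noncongruence groups can have exponents arbitrarily near $1$. This does not happen in the family we need.

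\begin{theorem}\label{thm:gap}
There is a $\delta_0=\delta_0(\G)>0$ such that none of the groups $\G(N)\cap\G\cap\alpha\G\alpha^{-1}$, with $N\ge1$ and $\alpha\in GL_2^+(\Q)$, has an exponent in $(1-\delta_0,1)$.
\end{theorem}

The case $\alpha=1$ is known; see \cite{AE,KSi}. We prove Theorem \ref{thm:gap} in \S\S2--3 by playing two hypothetical exceptions against each other, as in Siegel's theorem. In \S4 we show that only boundedly many exponents exceed $0.805$, and in \S5 that the others carry little mass on average. The bilinear estimates follow in \S6, and Theorem \ref{thm:main} in \S7.

Throughout, $m\sim M$ means $M\le m<2M$, and implied constants may depend on $f$ and $\eps$. Let $G=SL_2(\R)$ and
$$u(t)=\begin{pmatrix}1&t\\0&1\end{pmatrix},\quad T=u(1),\quad \sa(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix},\quad g_m=\begin{pmatrix}1&0\\0&m\end{pmatrix}.$$
We identify $\alpha\in GL_2^+(\Q)$ with $\alpha/\sqrt{\det\alpha}\in G$. The \emph{height} of $\alpha$ is the determinant of a primitive integral multiple of $\alpha$. The function $F(x)=(f|x)(i)$ on $\G\backslash G$ is bounded, as is each of its derivatives. Since $\G\cdot\G(N)=\G^c$ whenever $\G(N)\subset\G^c$, the form $f$ is primitive exactly when $F$ is orthogonal to all bounded functions on congruence quotients of $G$. This property is preserved by $f\mapsto f|\alpha$.

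\section{Almost equivariant sections of finite covers}

Let $\X=\varprojlim\G(N)\backslash G=SL_2(\Q)\backslash SL_2(\A)$, with its invariant probability measure. The group $G$ acts on the right. We let $GL_2^+(\Q)$ and $SL_2(\A_f)$ act on the left; these actions commute with $G$ and agree on $SL_2(\Q)$. For a compact open subgroup $K\subset SL_2(\A_f)$, let $\Av_K$ denote averaging over $K$. Let $K(N)$ be the closure of $\G(N)$.

Fix a compact neighbourhood $\Omega$ of $1$ in $G$. By Selberg's theorem $\lambda_1\ge3/16$ \cite{Sel}, there is a $C\ge1$ such that
\begin{equation}\label{eq:tau}
\Big\|\phi-\int\phi\Big\|^2\le C\sup_{h\in\Omega}\|\phi(\cdot\,h)-\phi\|^2\qquad(\phi\in L^2(\X)).
\end{equation}
By \cite{GMO}, the norm of $\Av_K\alpha\Av_K$ on functions of mean zero tends to $0$ as $\alpha\to\infty$ in $SL_2(\A_f)$, for each $K$. Hence
\begin{equation}\label{eq:mix}
\Av_K(\alpha\phi)\to\int\phi\quad\text{in }L^2(\X)\text{ as }\alpha\to\infty,
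\end{equation}
uniformly for $\phi$ in a compact subset of $L^2(\X)$.

A \emph{cover of level $K$} is the pull-back $W\to\X$ of a finite $G$-equivariant covering of $K\backslash\X$. It carries commuting actions of $G$ and $K$. Products of covers are taken over $\X$. We write $\Iso(W,W')$ for the cover formed by the bijections between fibres. We write $\alpha W$ for $W$ with its projection followed by $\alpha$; this has level $\alpha K\alpha^{-1}$.

For measurable sections $s,s'$ of a cover, put $\dist(s,s')=\meas\{s\ne s'\}$ and
$$\Err_h(s)=\{x\in\X: s(xh)\ne s(x)h\},\qquad D(s)=\sup_{h\in\Omega}\meas\Err_h(s).$$
We call $D(s)$ the \emph{defect} of $s$, and we call $s$ \emph{exact} if it is continuous and $G$-equivariant. The same terms apply to fibrewise maps between covers. Defects are subadditive under composition and are unchanged by translation by $\alpha$. Applying \eqref{eq:tau} to the indicator of $\{s=s'\}$ gives
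\begin{equation}\label{eq:dich}
\min\big(\dist(s,s'),\,1-\dist(s,s')\big)\le2C\big(D(s)+D(s')\big).
\end{equation}

The first two lemmas adapt arguments of Ab\'ert and Elek \cite{AE} and of Ioana \cite{Io}.

\begin{lemma}\label{lem:vote}
Every cover $W$ of degree $d$ has a level $K'$ with the following property. If $D(s)<1/(40Cd^2)$, then there is a $K'$-invariant section $\bar s$ with $\dist(s,\bar s)\le1/10$ and
$$D(\bar s)\le61C\sup_{h\in\Omega}\|\Av_{K'}1_{\Err_h(s)}\|^2\le 61C\,D(s).$$
\end{lemma}

\begin{proof}
Let $K$ be a level of $W$, and let $K'$ be the intersection of its open subgroups of index at most $d$. It is open, as $K$ is topologically finitely generated.

By \eqref{eq:dich}, two translates of $s$ under $K$ are at distance below $1/(10d^2)$ or above $1-1/(10d^2)$. The first alternative defines an equivalence relation. It has at most $d$ classes, because $d+1$ sections cannot be pairwise distinct at any point. The stabilizer of the class of $s$ is open and so contains $K'$. Thus $\dist(s,\kappa s)\le1/10$ for $\kappa\in K'$.

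For $\xi\in W$ above $x$, let $t(\xi)$ be the proportion of $\kappa\in K'$ with $(\kappa s)(x)=\xi$. Let $m(x)$ be the maximum of $t$ on the fibre, and choose a measurable $K'$-invariant section $\bar s$ attaining it. Then
$$1-\dist(s,\bar s)=\int m\ge\int\sum_\xi t(\xi)^2\ge\frac9{10}.$$
Put $e_h=\Av_{K'}1_{\Err_h(s)}$ and $e=\sup_h\|e_h\|$. We have $|t(\xi h)-t(\xi)|\le e_h(x)$, and hence $|m(xh)-m(x)|\le e_h(x)$. By \eqref{eq:tau} and Chebyshev's inequality, $\meas\{m<3/4\}\le45Ce^2$. Also $\meas\{e_h\ge1/4\}\le16e^2$. Outside these two sets $t(\bar s(x)h)>1/2$, which forces $\bar s(xh)=\bar s(x)h$.
\end{proof}

\begin{lemma}\label{lem:fixed}
If sections $s_n$ of a fixed cover $W$ satisfy $D(s_n)\to0$, then for large $n$ they are within distance $1/5$ of exact sections.
\end{lemma}

\begin{proof}
The space $K'\backslash W$ is a finite union of finite volume quotients of $G$, each of which has a spectral gap. The image of $\bar s_n$ in it is almost invariant, so it differs by a set of measure $o(1)$ from a union of components. For large $n$ that union has degree one over $K'\backslash\X$, and so it is an exact section.
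\end{proof}

The next lemma exploits the square in Lemma \ref{lem:vote}. Its threshold depends only on the degree. Commuting actions with spectral gap are used in a related way in \cite{DIP}.

\begin{lemma}\label{lem:key}
Let $W$ be a cover of degree $d$ having a section of defect below $1/(61Cd^2)$. Suppose there are $\alpha_n\to\infty$ in $SL_2(\A_f)$ and fibrewise maps $\iota_n:\alpha_nW\to W$ with $D(\iota_n)\to0$. Then $W$ has an exact section.
\end{lemma}

\begin{proof}
Let $\eta$ be the infimum of the defects of sections of $W$. Take any $s$ with $D(s)<1/(61Cd^2)$, and put $s_n=\iota_n\circ\alpha_ns$. Then
$$\Err_h(s_n)\subset\Err_h(\iota_n)\cup\alpha_n\Err_h(s).$$
The map $h\mapsto1_{\Err_h(s)}$ is continuous into $L^2(\X)$. So \eqref{eq:mix} gives
$$\sup_{h\in\Omega}\|\Av_{K'}1_{\Err_h(s_n)}\|\le D(\iota_n)^{1/2}+D(s)+o(1).$$
Lemma \ref{lem:vote}, applied to $s_n$ as $n\to\infty$, yields $\eta\le61C\,D(s)^2$. Hence $\eta\le61C\eta^2$, and therefore $\eta=0$. Now apply Lemma \ref{lem:fixed}.
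\end{proof}

\section{Proof of Theorem \ref{thm:gap}}

A \emph{torsor} under a finite group $Q$ is a cover on which $Q$ acts by exact automorphisms, simply transitively on each fibre. We first express the congruence subgroup property of $SL_2(\Z[1/\ell])$ in this language. The same input is used in \cite{Th,Be,CDT}.

\begin{lemma}\label{lem:serre}
Let $P$ be a connected torsor of level $K(M_0)$ under a group $Q\ne1$. If $u(M_0/m)P\cong P$ for a positive integer $m$, then $m\mid M_0^2$.
\end{lemma}

\begin{proof}
Suppose that $M_0^2/m\notin\Z_\ell$. The $\alpha\in SL_2(\A_f)$ with $\alpha P\cong P$ form an open subgroup. Its intersection with $SL_2(\Q_\ell)$ contains $u(M_0/m)$ and the transpose of $u(M_0)$, whose product has nonintegral trace. A noncompact open subgroup of $SL_2(\Q_\ell)$ is the whole group. So $\alpha P\cong P$ for all $\alpha$ in $\Sigma=SL_2(\Q_\ell)\times K^\ell$, where $K^\ell$ is the part of $K(M_0)$ away from $\ell$.

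The $G$-equivariant homeomorphisms of $P$ covering elements of $\Sigma$ form a locally compact extension $\E$ of $\Sigma$ by $Q$. It contains $K(M_0)$ as an open subgroup. Let $\Delta=SL_2(\Q)\cap\Sigma$. By Serre's theorem \cite{Ser}, every finite index subgroup of $SL_2(\Z[1/\ell])$ is a congruence subgroup, so the profinite completion of $\Delta$ is $K^\ell$.

Fix $\xi\in P$ above the identity coset. Each $\g\in\Delta$ has a unique lift $\tilde\g\in\E$ with $\tilde\g\xi=\xi\g$, and $\g\mapsto\tilde\g$ is a homomorphism onto the stabilizer of $\xi G$. Its image is dense, because connectedness gives $U\xi G=P$ for every open subgroup $U$ of $K(M_0)$.

Consider the centralizer of $Q$ in the preimage of $SL_2(\Q_\ell)$. It has finite index there, so it maps onto $SL_2(\Q_\ell)$. Its commutator subgroup $\E_\ell$ is a perfect central extension of $SL_2(\Q_\ell)$, closed and normal in $\E$. The quotient $\E/\E_\ell$ is a profinite extension of $K^\ell$ in which $\Delta$ is dense, so it equals $K^\ell$. Hence $Q\subset\E_\ell$. As $\E_\ell$ is perfect, $\E=\E_\ell\times K^\ell$. Thus the central extension $\E_\ell$ splits over $\Delta$.

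We finish with an argument of Deligne \cite{De}. Pull $\E_\ell$ back to $SL_2(\Q)$. By Serre's theorem, any conjugate of the splitting agrees with it on a congruence subgroup of $\Delta$. The lifts of these congruence subgroups therefore define a group topology. Its completion is a central extension by $Q$ of $SL_2$ over the finite adeles away from $\ell$. The Baer difference of this extension and $\E_\ell$ is a central extension of $SL_2(\A_f)$ that splits over $SL_2(\Q)$. By Moore's theorem \cite{Mo}, every such finite topological extension is trivial. So the perfect extension $\E_\ell$ splits, and $Q=1$, a contradiction.
\end{proof}

For the rest of this section we may shrink $\G$. We assume that it is normal in $SL_2(\Z)$ and that $\G^c=\G(M_0)$. Then $\G\backslash G$ pulls back to a connected torsor $P$ of level $K(M_0)$ under $Q=\G(M_0)/\G$. A matrix of height $m$ lies in $SL_2(\Z)g_mSL_2(\Z)$, so it suffices to study the $(Q\times Q)$-torsors $P\times g_mP$.

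Let $H$ be a proper subgroup of $Q\times Q$ that surjects onto both factors. By Goursat's lemma,
\begin{equation}\label{eq:gours}
(P\times g_mP)/H\subset\Iso(P_1,g_mP_2)
\end{equation}
for certain nontrivial quotient torsors $P_1,P_2$ of $P$. Note that $u(M_0/m)=g_mu(M_0)g_m^{-1}$ acts on $g_mP_2$.

\begin{cor}\label{cor:orth}
Let $f$ be primitive. If the height of $\alpha$ does not divide $M_0^2$, then $F(\alpha x)\overline{F(x)}$ has mean zero.
\end{cor}

\begin{proof}
Let $m$ be the height. If $P\times g_mP$ were disconnected, a component would give an exact section of a cover \eqref{eq:gours}. Then $u(M_0/m)P_1\cong P_1$, contrary to Lemma \ref{lem:serre}. So the mean may be computed on all of $P\times g_mP$. It vanishes because $F$ and its $SL_2(\Z)$-translates sum to zero on each fibre of $P$.
\end{proof}

We now prove Theorem \ref{thm:gap}. Suppose that it fails along the groups $\Lambda_n=\G(N_n)\cap\G\cap g_{m_n}\G g_{m_n}^{-1}$. By Cheeger's inequality there are sets $S_n\subset\Lambda_n\backslash G$, of normalized measure in $(0,1/2]$, with
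$$\sup_{h\in\Omega}\meas(S_n\triangle S_nh)=o(\meas S_n).$$
A union of components of $P\times g_{m_n}P$ maps equivariantly onto $\Lambda_n\backslash G$. The preimage of $S_n$ defines a section $s_n$ of the cover formed by the subsets of the fibres of $P\times g_{m_n}P$. It satisfies $D(s_n)=o(\meas S_n)$.

For large $n$, $s_n$ is not within $1/5$ of an exact section. Otherwise, by \eqref{eq:dich}, the preimage of $S_n$ would differ from an invariant set by $O(D(s_n))$. The conditional expectation of an invariant set on $\Lambda_n\backslash G$ is constant, so we would get $\meas S_n\ll D(s_n)$. In particular $m_n\to\infty$, by Lemma \ref{lem:fixed}.

The subset $s_n(x)$ determines an orbit of $Q\times Q$ on its own subsets. By \eqref{eq:tau}, this orbit is independent of $x$ outside a set of measure $o(1)$. Along a subsequence we thus obtain a fixed subgroup $H$ and sections of $(P\times g_{m_n}P)/H$ with defect $o(1)$. The subgroup $H$ is proper, as $s_n$ is not near an exact section. It surjects onto both factors, by Lemma \ref{lem:fixed} and the connectedness of $P$.

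Put $\alpha_n=u(M_0/m_n)$. Using \eqref{eq:gours} to transport the action of $\alpha_n$ from $g_{m_n}P_2$ to $P_1$, we get fibrewise bijections
$$\theta_n:\alpha_nP_1\to P_1,\qquad D(\theta_n)\to0.$$
The degree of $W=\Iso(\alpha_jP_1,P_1)$ does not depend on $j$. Fix $j$ so large that $m_j>M_0^2$ and that $\theta_j$ meets the threshold of Lemma \ref{lem:key}. Since $\alpha_n$ commutes with $\alpha_j$, the rule $\phi\mapsto\theta_n\circ\phi\circ(\alpha_j\theta_n)^{-1}$ is a fibrewise map $\alpha_nW\to W$. Its defect is at most $2D(\theta_n)$. Lemma \ref{lem:key} gives $\alpha_jP_1\cong P_1$, which contradicts Lemma \ref{lem:serre}. \qed

\section{Exponents and horocycle integrals}

Put $\s_0=0.805$. By Kim and Sarnak \cite{KS}, the exponents $\s\ne1$ of congruence groups are at most $1/2+7/64$. The proof below is a squaring argument of a kind used in spectral graph theory (cf. \cite{BRS}).

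\begin{lemma}\label{lem:few}
A subgroup of index $d$ in a congruence group has $O_d(1)$ exponents above $\s_0$, counted with multiplicity.
\end{lemma}

\begin{proof}
View the corresponding eigenfunctions as $r$ orthonormal sections of a flat unitary bundle of rank $d$ on the congruence quotient, which we give total mass $1$. Let $U(x)$ be the $d\times r$ matrix with these columns, and let $|\cdot|$ be the Hilbert--Schmidt norm. Then $B=U^*U/|U|$ is a matrix-valued function on the congruence quotient. We have $|B|\le|U|$, $\int|U|^2=r$ and $\int U^*U=I_r$. Treating the sets $|U|\le r^{1/4}$ and $|U|>r^{1/4}$ separately gives $|\int B|\le2r^{1/4}$.

Let $h=\sa(y)$ with $y\ge1$. The spherical function of exponent $\s$ is at least $y^{\s-1}$ at $h$, so $\int\tr(U(xh)U(x)^*)\ge ry^{\s_0-1}$. On the other hand,
$$|\tr(U(xh)U(x)^*)|^2\le d\,|U(xh)|\,|U(x)|\,\tr(B(xh)B(x)).$$
Cauchy--Schwarz and the Kim--Sarnak bound, applied to $B$, give
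$$d^{-1}ry^{-0.39}\le\int\tr(B(xh)B(x))\le4r^{1/2}+O(ry^{-25/64}).$$
Since $25/64>0.39$, choosing $y$ large in terms of $d$ bounds $r$.
\end{proof}

From now on $f$ is primitive. Replacing $f(z)$ by $f(wz)$, we assume that $w=1$ and $T\in\G$. Then $\G^c$ contains some $\G_1(N)$. By Lemma \ref{lem:few}, the eigenfunctions of exponent above $\s_0$ on all the groups $\G\cap\G_1(N)$ span a finite-dimensional space. Replacing $\G$ by $\G\cap\G_1(N_0)$ for a suitable $N_0\ge5$, we arrange that
\begin{itemize}
\item[(i)] the congruence closure of $\G$ is $\G_*=\G_1(N_0)$;
\item[(ii)] every eigenfunction of exponent above $\s_0$ on any $\G\cap\G_1(N)$ is invariant under $\G$.
\end{itemize}
We take $\delta_0$ and $M_0$ from Theorem \ref{thm:gap} and Corollary \ref{cor:orth} for this $\G$.

Let $\rho$ be a finite-dimensional unitary representation of $\G_*$ with finite image, and let $v$ be a unit vector fixed by $T$. For a smooth function $\Phi$ on $G$ with $\Phi(\g x)=\rho(\g)\Phi(x)$, put
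$$I(N)=\int_0^1\langle\Phi(u(t)\sa(1/N)),v\rangle\,dt.$$
Let $\Sob(\Phi)$ be the $L^2$-Sobolev norm of order $4$ on $\G_*\backslash G$. Let $\Phi_\s$ be the projection of $\Phi$ to the $G$-space generated by the eigenfunctions of exponent $\s$. Thus $\sum_\s\Sob(\Phi_\s)^2\le\Sob(\Phi)^2$. When $\Phi$ is a weight $0$ eigenfunction of exponent $\s$, we have $I(N)=c(\Phi)N^{\s-1}$. Let $\nu(\s)$ be the sum of $|c(\Phi)|^2$ over an orthonormal basis of such eigenfunctions.

Below, $c(\g)$ is the lower left entry of $\g$, and $\tilde\omega(s)=\int_0^\infty\omega(t)t^{s-1}dt$.

\begin{lemma}\label{lem:spec}
The following hold uniformly in $\rho$, $v$ and $N,L\ge1$.

{\rm(a)} We have $\sum_\s\nu(\s)\ll1$ and
$$I(N)=\sum_\s\beta_\s N^{\s-1}+O(\Sob(\Phi)N^{-1/2}),\qquad\beta_\s\ll\Sob(\Phi_\s)\nu(\s)^{1/2},$$
where $\beta_\s N^{\s-1}$ is the contribution of $\Phi_\s$.

{\rm(b)} If all $\langle\rho(\g)v,v\rangle$ are real and $\omega\in C_c^\infty(0,\infty)$, then
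\begin{multline*}
L^{-2}\sum_{\g\in\langle T\rangle\backslash\G_*/\langle T\rangle}\omega(c(\g)/L)\langle\rho(\g)v,v\rangle\\
=\sum_\s b(\s)\tilde\omega(2\s)\nu(\s)L^{2\s-2}+O_\omega(L^{-1}),
\end{multline*}
where $b$ is a fixed positive continuous function on $(1/2,1]$.
\end{lemma}

\begin{proof}
We use the spectral theory of Eisenstein series with unitary multiplier \cite{He}. Decompose $\Phi$ by weight, and then spectrally. Cusp forms contribute nothing to $I(N)$. The scattering matrix is unitary on the critical line, so Cauchy--Schwarz and Plancherel bound the continuous part by $O(\Sob(\Phi)N^{-1/2})$.

The remaining eigenfunctions arise from weight $0$ by raising or lowering. After normalization, passing to weight $\pm2l$ multiplies the size of the constant term by $\prod_{0\le j<l}((j+1-\s)/(j+\s))^{1/2}\le1$. This gives the bound for $\beta_\s$. Bessel's inequality, applied to the incomplete Eisenstein series formed from $v$ and a fixed nonnegative bump on $1\le y\le2$, gives $\sum\nu(\s)\ll1$.

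For (b), the $(v,v)$ entry of the weight $0$ scattering matrix is
$$2\sqrt\pi\,\frac{\G(s-1/2)}{\G(s)}\sum_{c(\g)>0}\langle\rho(\g)v,v\rangle c(\g)^{-2s}.$$
It has modulus at most $1$ on $\operatorname{Re}s=1/2$. To the right of this line it is bounded away from its poles. The poles are simple, lie at exponents $\s$, and have residue a fixed positive multiple of $\nu(\s)$. Apply Mellin inversion and move the contour to $\operatorname{Re}s=1/2$.
\end{proof}

\section{The exceptional spectrum on average}

Let $\rho_m$ be the permutation representation of $\G_*$ on $\G\backslash\G_*g_m\G_*$. This set has $O(m^{1+\eps})$ elements, and $[g]$ denotes the basis vector attached to $\G g$. Put
$$v_m=m^{-1/2}\sum_{j\bmod m}[g_mT^j],\qquad F_m(x)=m^{-1/2}\sum_gF(gx)[g].$$
Then $v_m$ is a unit vector fixed by $T$. The function $F_m$ transforms by $\rho_m$, and it and its derivatives are $O(m^\eps)$. With $V(y)=y^{k/2}e^{-2\pi y}$,
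\begin{equation}\label{eq:Um}
\langle F_m(u(t)\sa(y)),v_m\rangle=\sum_{n\ge1}\frac{\lambda(mn)}{\sqrt{mn}}V(ny)e(nt).
\end{equation}
Put $\Phi^{m,m'}=F_m\otimes\overline{F_{m'}}$, a function of weight $0$. Write $\nu_m$ and $\nu_{m,m'}$ for the function $\nu$ attached to $(\rho_m,v_m)$ and to $(\rho_m\otimes\rho_{m'},v_m\otimes v_{m'})$.

We estimate both factors in the bound for $\beta_\s$. For the first, the point is that the matrix coefficients of $\Phi^{m,m'}$ involve only congruence Hecke operators.

\begin{lemma}\label{lem:phi}
For $M>N_0$, with $m,m'$ running over primes,
$$\sum_{m,m'\sim M}\sum_\s\Sob(\Phi^{m,m'}_\s)^2M^{2\s-1}\ll M^{2+\eps}.$$
\end{lemma}

\begin{proof}
Let $h=\sa(M^2)$ and $\Psi(x)=\sum_{\g\in\G\backslash\G_*}F(\g xh)\overline{F(\g x)}$. This is a bounded function on $\G_*\backslash G$, and its derivatives of order $j$ are $O(M^{2j})$. Its mean is a matrix coefficient of the lowest weight vector $F$, and so is $O(M^{-k})$. Let $T_m$ be the unnormalized Hecke operator of $\G_*g_m\G_*$. Then $\langle F_m(xh),F_m(x)\rangle=m^{-1}T_m\Psi(x)$, whence
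\begin{equation}\label{eq:hecke}
\sum_{m,m'\sim M}\langle\Phi^{m,m'}(\cdot\,h),\Phi^{m,m'}\rangle=\Big\|\sum_{m\sim M}m^{-1}T_m\Psi\Big\|^2.
\end{equation}

On an infinite-dimensional automorphic representation $\pi$ of level $N_0$ and spectral parameter $t_\pi$, the operator $T_m$ acts by $m^{1/2}\lambda_\pi(m)$, where
$$\sum_{m\sim M}|\lambda_\pi(m)|^2\ll M^{1+\eps}(1+|t_\pi|)^\eps.$$
For Maass forms this is Iwaniec's bound, see \cite[\S19]{DFI}; in the other cases $|\lambda_\pi(m)|\le2$. Hence \eqref{eq:hecke} is $O(M^{1+\eps})$.

On the left of \eqref{eq:hecke}, the tempered spectrum contributes $O(M^{-1+\eps})$ for each pair. Each exponent $\s$ contributes at least $\|\Phi^{m,m'}_\s\|^2M^{2\s-2}$. Finally $\Sob(\Phi^{m,m'}_\s)\ll\|\Phi^{m,m'}_\s\|$, since this is a weight $0$ eigenfunction with bounded eigenvalue.
\end{proof}

For the second factor we count double cosets. Let $q>0$ be a multiple of $N_0$. The elements of $\langle T\rangle\backslash\G_*/\langle T\rangle$ with $c(\g)=q$ are indexed by their upper left entry $r$, which ranges over
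$$A_q=\{r\in(\Z/q)^\times:r\equiv1\bmod N_0\}.$$
Let $n(m,q,r)$ be the number of elements of $\langle T\rangle\backslash\G/\langle T\rangle$ with lower left entry $mq$ and upper left entry congruent to $r$ modulo $q$. These are represented by those matrices $g_mT^i\g T^jg_m^{-1}$, with $i,j$ modulo $m$, that lie in $\G$. Therefore
\begin{equation}\label{eq:coef}
\langle\rho_m(\g)v_m,v_m\rangle=n(m,q,r)/m.
\end{equation}
Fix a nonnegative $\omega_0\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,2]$. For $M\ge1$ put
$$B(q,r)=M^{-2}\sum_m\omega_0(m/M)n(m,q,r),\qquad L=M^{2-2\s_0}=M^{0.39}.$$

\begin{lemma}\label{lem:count}
There are constants $C_\s$, indexed by the exponents $\s>\s_0$ of $\G$, such that $B(q,r)=B_0(q)+R(q,r)$, where
$$B_0(q)=\prod_{p\mid q,\ p\nmid N_0}(1-p^{-2})^{-1}\sum_\s C_\s(qM)^{2\s-2},$$
$$\sum_{r\in A_q}|R(q,r)|^2\ll q^2L^{-2},\qquad\sum_{r\in A_q}R(q,r)\ll qL^{-1}.$$
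\end{lemma}

\begin{proof}
Put $q'=q/N_0$, $H_0=\G\cap\G_0(q)$ and $H_1=\G\cap\G_1(q)$. By (i), $H_0/H_1=A_q$ and
$$[\G:H_1]=q'^2\prod_{p\mid q,\ p\nmid N_0}(1-p^{-2}).$$
Let $H$ be $H_0$ or $H_1$, so that $g_{q'}^{-1}Hg_{q'}\subset\G_*$. Apply Lemma \ref{lem:spec}(a) to the permutation representation on $H\backslash g_{q'}\G_*$ and the vector $q'^{-1/2}\sum_{j\bmod q'}[g_{q'}T^j]$. For a scalar function $\Phi$ on $H\backslash G$ this gives
\begin{equation}\label{eq:scalar}
\int_0^1\Big(\Phi-\sum_{\s>\s_0}\Phi_\s\Big)\big(u(t)\sa(1/(q'N))\big)\,dt\ll q^{-1/2}\Sob(\Phi)N^{\s_0-1}.
\end{equation}
Here $\Sob$ is computed on $H\backslash G$ with a Haar measure independent of $H$.

Let $\psi(c,d)=c\,\omega_0(c)\omega_1(d)$, where $\omega_1\in C_c^\infty(\R)$ has integral $1$. For $x\in G$ with bottom row $(c,d)$, put $\psi_{q'}(x)=\psi(c/\sqrt{q'},d/\sqrt{q'})$. Given a function $\xi$ on $A_q$, take
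$$\Phi(x)=\sum_{\g\in\langle T\rangle\backslash H_0}\xi(\g H_1)\psi_{q'}(\g x),\qquad N=(N_0M)^2.$$
Unfolding shows that the integral of $\Phi$ over the horocycle in \eqref{eq:scalar} is
$$(q'N_0^2)^{-1}\sum_r\xi(r)B(q,r).$$
For each $x$, the series evaluates $\psi$ at distinct primitive vectors of a unimodular lattice, so it has $O(1)$ nonzero terms. Hence $\Sob(\Phi)^2\ll q\sum|\xi(r)|^2$ on $H_1\backslash G$. If $\xi=1$, then also $\Sob(\Phi)^2\ll q$ on $H_0\backslash G$.

Let $\s>\s_0$. By (ii), $\Phi_\s$ is unchanged if $\Phi$ is replaced by its average over $H_1\backslash\G$, namely
$$[\G:H_1]^{-1}\sum_r\xi(r)\sum_{\g\in\langle T\rangle\backslash\G}\psi_{q'}(\g x).$$
The constant terms of vectors of exponent $\s$ are homogeneous of degree $2\s-2$ in the bottom row. So the $\s$-component of the inner series is $q'^\s$ times a fixed function. Its horocycle integral is then a constant times $q'^\s(q'N)^{\s-1}$. These terms give $B_0(q)$.

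Now \eqref{eq:scalar} with $H=H_1$ gives $\sum_r\xi(r)R(q,r)\ll qL^{-1}(\sum|\xi(r)|^2)^{1/2}$ for all $\xi$, which is the first bound. Taking $H=H_0$ and $\xi=1$ gives the second.
\end{proof}

\begin{lemma}\label{lem:nu}
With $m,m'$ running over all integers and $\s$ over $[0.51,\s_0]$,
$$\sum_{m\sim M}\sum_\s\nu_m(\s)L^{2\s-1}\ll M^{1+\eps},\qquad
\sum_{m,m'\sim M}\sum_\s\nu_{m,m'}(\s)L^{2\s-1}\ll M^{2+\eps}.$$
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the finite set of numbers $\s+\s'-1$, where $\s,\s'>\s_0$ are exponents of $\G$. It contains these exponents themselves, as $\s'=1$ is allowed. Applying a polynomial in $t\,d/dt$ to $\omega_0$, choose $\omega$ with
$$\tilde\omega(2s)=\tilde\omega_0(2s)\prod_{\zeta\in\mathcal Z,\ \zeta>\s_0}(s-\zeta)^2.$$
This is nonnegative on $(1/2,1]$ and bounded below on $[0.51,\s_0]$.

Sum Lemma \ref{lem:spec}(b), giving each of $m,m'$ the weight $M^{-2}m\,\omega_0(m/M)$, respectively $M^{-2}m'\omega_0(m'/M)$. All spectral terms are nonnegative. By \eqref{eq:coef}, it suffices to prove for $j=1,2$ that
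$$L^{-2}\sum_{N_0\mid q}\omega(q/L)\sum_{r\in A_q}B(q,r)^j\ll L^{-1+\eps}.$$
Since $B_0(q)\ll1$, Lemma \ref{lem:count} shows that the terms involving $R$ contribute $O(L^{-1})$.

The remaining summand $|A_q|B_0(q)^j$ is a fixed linear combination of the functions $q\,h(q/N_0)(qM)^{2\zeta-2}$ with $\zeta\in\mathcal Z$. Here $h(n)$ is a product of factors $1+O(1/p)$ over the primes $p\mid n$. Writing $h$ as a convolution with $1$ gives $\sum_{n\le x}h(n)=cx+O(x^\eps)$. So the term of index $\zeta$ contributes
$$\ll(LM)^{2\zeta-2}\big(|\tilde\omega(2\zeta)|+L^{-1+\eps}\big).$$
If $\zeta>\s_0$, then $\tilde\omega(2\zeta)=0$. If $\zeta\le\s_0$, then $(LM)^{2\zeta-2}\le L^{-1}$.
\end{proof}

\section{Bilinear and trilinear sums}

Theorem \ref{thm:main} will be deduced from the following estimates.

\begin{theorem}\label{thm:bil}
There is a $\delta_1>0$ with the following properties.

{\rm(a)} Let $|x_m|\le1$. Suppose either that $M\le N^{\delta_1}$, or that $M\le N^{0.334}$ and $x_m$ is supported on primes. Then
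$$\sum_{n\sim N}\Big|\sum_{m\sim M}x_m\lambda(mn)\Big|^2\ll M^2N^{1+\eps}(M^{-1}+N^{-\delta_1}).$$

{\rm(b)} Let $N=N_1N_2$ with $1\le N_1\le N_2$, and let $M\le N^{0.502}$. Let $\phi_m$ be smooth functions supported in $[1/2,2]^2$ whose derivatives of order at most $20$ are bounded by $Z$. Then
$$\sum_{m\sim M}\Big|\sum_{n_1,n_2}\lambda(mn_1n_2)\phi_m\Big(\frac{n_1}{N_1},\frac{n_2}{N_2}\Big)\Big|\ll ZMN^{1-\delta_1}.$$
\end{theorem}

The exponents above $\s_0$ are too large for the estimates of \S5. Because they are few, a trivial bound at a shorter length controls them.

\begin{lemma}\label{lem:interp}
Let $J(Y)=\sum\beta_\s Y^{\s-1}$ have at most $r$ terms, all with $1/2\le\s\le1-\delta_0$. Then for $t\ge0$,
$$J(e^tY)\ll_r(1+t)^re^{-\delta_0t}\sum_{0\le i<r}|J(e^iY)|.$$
\end{lemma}

\begin{proof}
Let $\sum_{i<r}c_iz^i$ be the polynomial of least degree that agrees with $z^t$ at the points $z=e^{\s-1}$. Then $J(e^tY)=\sum c_iJ(e^iY)$. Divided differences are bounded by derivatives, so Newton's formula gives $c_i\ll_r(1+t)^re^{-\delta_0t}$.
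\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bil}]
We may assume that $N$ is large.

(a) Let $I_{m,m'}$ be the horocycle integral of $\Phi^{m,m'}$ against $v_m\otimes v_{m'}$. By \eqref{eq:Um},
$$I_{m,m'}(Y)=\frac1{\sqrt{mm'}}\sum_n\lambda(mn)\overline{\lambda(m'n)}\frac{V(n/Y)^2}n.$$
The sum in (a) is therefore $\ll MN\sum_{m,m'}|I_{m,m'}(N)|$, with $m,m'\sim M$ in the support of $x$. By \eqref{eq:ms} and the divisor bound, for $1\le Y\le N$,
\begin{equation}\label{eq:triv}
2|I_{m,m'}(Y)|\le I_{m,m}(Y)+I_{m',m'}(Y),\qquad\sum_{m\sim M}I_{m,m}(Y)\ll N^\eps.
\end{equation}
Each $m$ occurs in $O(1)$ pairs with $mm'/\gcd(m,m')^2\le M_0^2$. These pairs contribute $O(N^\eps)$ to $\sum|I_{m,m'}(N)|$, which is acceptable, and we omit them from now on.

For the other pairs, every $g_mT^jg_{m'}^{-1}$ has height above $M_0^2$. So $\beta_1=0$ by Corollary \ref{cor:orth}. The exponents of $\rho_m\otimes\rho_{m'}$ are those of the point stabilizers $\G_*\cap g^{-1}\G g\cap g'^{-1}\G g'$. By Theorem \ref{thm:gap}, none lies in $(1-\delta_0,1)$. Lemma \ref{lem:spec}(a) gives $I_{m,m'}(N)\ll N^{\eps-\delta_0}$. This settles the case $M\le N^{\delta_1}$, provided $\delta_1\le\delta_0/2$.

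Now let $m\ne m'$ be primes and $N_0<M\le N^{0.334}$. Let $J_{m,m'}$ be the part of $I_{m,m'}$ coming from exponents above $\s_0$. Lemmas \ref{lem:phi} and \ref{lem:nu} and Cauchy--Schwarz give
$$\sum_{m,m'}\sum_{0.51\le\s\le\s_0}|\beta_\s|(ML)^{\s-1/2}\ll M^{2+\eps}.$$
For $N^{0.999}\le Y\le N$ we have $Y\ge ML=M^{1.39}$, and hence
\begin{equation}\label{eq:rem}
\begin{split}
\sum_{m,m'}|I_{m,m'}(Y)-J_{m,m'}(Y)|&\ll M^{2+\eps}\big(Y^{-0.195}M^{-0.42395}+Y^{-0.49}\big)\\
&\ll MN^{-0.002}.
\end{split}
\end{equation}
The last step uses $0.334\cdot0.57605-0.999\cdot0.195<-0.0024$. With \eqref{eq:triv}, this gives $\sum|J_{m,m'}(Y)|\ll MN^\eps$ in the same range.

The group $\G_*$ is transitive on $\mathbb P^1(\mathbb F_m)\times\mathbb P^1(\mathbb F_{m'})$. So the set underlying $\rho_m\otimes\rho_{m'}$ has at most $[\G_*:\G]^2$ orbits, and each stabilizer has index at most $[\G_*:\G]^2$ in a congruence group. By Lemma \ref{lem:few}, $J_{m,m'}$ has a bounded number of terms. Lemma \ref{lem:interp} with $Y=N^{0.999}$ now gives
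$$\sum_{m,m'}|J_{m,m'}(N)|\ll MN^{\eps-\delta_0/1000}.$$
Together with \eqref{eq:rem} at $Y=N$, this proves (a).

(b) Put $\vartheta=(N_1/N_2)^{1/2}\le1$ and $\phi(s,t)=\overline{\phi_m(s,t)}\sqrt{st}/V(st)$. Define
$$\psi(c,d)=\int\phi(c,t)e(dt)\,dt,\qquad\Theta(x)=\vartheta^{-1}\sum_{0\ne\xi\in\Z^2}\psi(\xi x/\vartheta).$$
Then $\Theta$ is invariant under $SL_2(\Z)$, and Poisson summation gives
$$\Theta(u(t)\sa(y))=\sqrt y\sum_{n_1,n_2}\phi(n_1\sqrt y/\vartheta,\,n_2\sqrt y\,\vartheta)\,e(n_1n_2t).$$
Let $\ell(x)$ be the length of a shortest nonzero vector of $\Z^2x$. Summing along lines parallel to that vector shows that $\Theta$ and its derivatives of order at most $4$ are $O(Z/\ell(x))$. Multiply $\Theta$ by a smooth function of $\ell(x)$ equal to $1$ for $\ell\ge1/N$ and to $0$ for $\ell\le1/(2N)$. This does not change $\Theta(u(t)\sa(y))$ for $1/N\le y\le1$. Now $\Phi=F_m\overline\Theta$ satisfies $\Sob(\Phi)\ll ZN^\eps$.

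By \eqref{eq:Um}, the horocycle integral of $\Phi$ against $v_m$ is
$$I_m(Y)=\frac1{Y\sqrt m}\sum_{n_1,n_2}\lambda(mn_1n_2)\,\phi_m\Big(\frac{n_1}{\vartheta\sqrt Y},\frac{n_2\vartheta}{\sqrt Y}\Big)\qquad(1\le Y\le N).$$
Thus \eqref{eq:ms} gives $\sum_{m\sim M}|I_m(Y)|\ll ZM^{1/2}N^\eps$, and we must save a power at $Y=N$.

Let $J_m$ be the part of $I_m$ coming from exponents above $\s_0$. Since $f$ is primitive, $\beta_1=0$. As in (a), $J_m$ has boundedly many terms, all with $\s\le1-\delta_0$. For $N^{0.999}\le Y\le N$, the first bound of Lemma \ref{lem:nu} and Cauchy--Schwarz give
\begin{align*}
\sum_{m\sim M}|I_m(Y)-J_m(Y)|&\ll ZMN^\eps\big(Y^{-0.195}M^{-0.11895}+Y^{-0.49}\big)\\
&\ll ZM^{1/2}N^{-0.003},
\end{align*}
since $0.502\cdot0.38105-0.999\cdot0.195<-0.0035$. Lemma \ref{lem:interp} then gives $\sum_m|J_m(N)|\ll ZM^{1/2}N^{\eps-\delta_0/1000}$ as before, and (b) follows.
\end{proof}

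\section{Proof of Theorem \ref{thm:main}}

We use a variant of Linnik's identity and Vinogradov's grouping of prime factors (cf. \cite[Chapter 13]{IK}). Fix $\eta\in(0,10^{-4})$, small in terms of $\delta_1$, and put $z=X^\eta$. All coefficients below are $O(X^\eps)$. By \eqref{eq:ms}, any set of $O(X/z)$ integers $n\ll X$ contributes $O(X^{1-\eta/2+\eps})$, and we call such sets negligible.

Let $h_1$ be the restriction of $\mu$ to integers with no prime factor above $X^{1/4}$. Let $h_i$ be its $i$-fold Dirichlet convolution, and let $\tau_j$ be the $j$-fold divisor function, with $\tau_0$ the indicator of $1$. Then $h_j*\tau_j$ is the restriction of $\tau_j$ to integers whose prime factors all exceed $X^{1/4}$. An integer $n\le X$ has $r\le3$ such prime factors, and
\begin{align*}
1_{r=1}&=3-\tfrac32\,2^r+\tfrac13\,3^r&&(1\le r\le3),\\
(-1)^r&=4\cdot1_{r=0}-6+4\cdot2^r-3^r&&(0\le r\le3).
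\end{align*}
The integers $n\le X^{1/4}$, and those divisible by the square of a prime above $z$, form a negligible set. Outside it, the indicator of the primes equals
$$3\,h_1*\tau_1-\tfrac32\,h_2*\tau_2+\tfrac13\,h_3*\tau_3,$$
and $\mu=4h_1-6\,h_2*\tau_1+4\,h_3*\tau_2-h_4*\tau_3$. It therefore suffices to save a power of $X$ in
\begin{equation}\label{eq:final}
\sum_{dl\le X}h_i(d)\tau_j(l)\lambda(dl)\qquad(1\le i\le4,\ 0\le j\le3).
\end{equation}

\medskip
\emph{The terms with $d>z$.} The function $h_i$ is multiplicative and vanishes at $p^a$ for $a>4$. List the prime power factors of $d$ in decreasing order of the primes. Write $d=md'$, where $m$ is the shortest initial product exceeding $z$. Apart from a negligible set, either $z<m\le z^5$, or $m$ is a prime in $(z,X^{1/4}]$.

Put $n=d'l$ and split into ranges $m\sim M$, $n\sim N$. We may assume $X/z\le MN\le X$. Only two conditions link $m$ with $(d',l)$: that $mn\le X$, and that every prime factor of $d'$ is smaller than every prime factor of $m$. The truncated Perron formula removes both at the cost of a factor $(\log X)^2$. We are left with sums
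$$\sum_{m\sim M}\sum_{n\sim N}x_my_n\lambda(mn),\qquad x_m,y_n\ll X^\eps.$$
In the first case $M\le z^5\le N^{\delta_1}$. In the second, $x_m$ is supported on primes and $M\le X^{1/4}\le N^{0.334}$. By Cauchy--Schwarz and Theorem \ref{thm:bil}(a), each sum is
$$\ll X^{1+\eps}(z^{-1/2}+X^{-\delta_1/4}).$$

\medskip
\emph{The terms with $d\le z$.} These are negligible when $j=0$. For $j\ge1$, replace the condition $dl\le X$ by a smooth cutoff that passes from $1$ to $0$ on $[X,X+X/z]$. The error is negligible.

Write $l=n_1n_2n_3$, fixing $3-j$ of the variables at $1$. Insert smooth dyadic partitions, and label the ranges so that $N_3\le N_1\le N_2$. Put $N=N_1N_2$ and $m=dn_3$, so that $m\le2zN^{1/2}$. The ranges with $N<X^{1/2}$ are negligible. In the others $m\le N^{0.502}$ and $mN\ll X$. Theorem \ref{thm:bil}(b) applies with $Z\ll z^{20}$, and it gives the bound $X^{1+20\eta-\delta_1/2+\eps}$.

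For small $\eta$, both parts of \eqref{eq:final} are $O(X^{1-\delta})$ with $\delta>0$. This proves Theorem \ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{AE} M. Ab\'ert and G. Elek, \emph{Dynamical properties of profinite actions}, Ergodic Theory Dynam. Systems 32 (2012); arXiv:1005.3188.

\bibitem{ASD} A. O. L. Atkin and H. P. F. Swinnerton-Dyer, \emph{Modular forms on noncongruence subgroups}, Proc. Sympos. Pure Math. 19 (1971).

\bibitem{BRS} B. Barak, P. Raghavendra and D. Steurer, \emph{Rounding semidefinite programming hierarchies via global correlation}, FOCS 2011.

\bibitem{Be} G. Berger, \emph{Hecke operators on noncongruence subgroups}, C. R. Acad. Sci. Paris 319 (1994).

\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. 38 (2025); arXiv:2109.09040.

\bibitem{De} P. Deligne, \emph{Extensions centrales non r\'esiduellement finies de groupes arithm\'etiques}, C. R. Acad. Sci. Paris 287 (1978).

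\bibitem{DIP} D. Drimbe, A. Ioana and J. Peterson, \emph{Cocycle superrigidity for profinite actions of irreducible lattices}, arXiv:1910.08642.

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{The subconvexity problem for Artin $L$-functions}, Invent. Math. 149 (2002).

\bibitem{DI} W. Duke and H. Iwaniec, \emph{Bilinear forms in the Fourier coefficients of half-integral weight cusp forms and sums over primes}, Math. Ann. 286 (1990).

\bibitem{GMO} A. Gorodnik, F. Maucourant and H. Oh, \emph{Manin's and Peyre's conjectures on rational points and adelic mixing}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008); arXiv:math/0601127.

\bibitem{HBP} D. R. Heath-Brown and S. J. Patterson, \emph{The distribution of Kummer sums at prime arguments}, J. Reine Angew. Math. 310 (1979).

\bibitem{He} D. Hejhal, \emph{The Selberg trace formula for $PSL(2,\R)$}, Vol. 2, Lecture Notes in Math. 1001, Springer, 1983.

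\bibitem{Io} A. Ioana, \emph{Cocycle superrigidity for profinite actions of property (T) groups}, Duke Math. J. 157 (2011); arXiv:0805.2998.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.

\bibitem{KSi} D. Kelmer and L. Silberman, \emph{A uniform spectral gap for congruence covers of a hyperbolic manifold}, Amer. J. Math. 135 (2013); arXiv:1010.1010.

\bibitem{KS} H. Kim and P. Sarnak, \emph{Refined estimates towards the Ramanujan and Selberg conjectures}, appendix to a paper of H. Kim, J. Amer. Math. Soc. 16 (2003).

\bibitem{LL} W.-C. W. Li and L. Long, \emph{Fourier coefficients of noncongruence cuspforms}, Bull. Lond. Math. Soc. 44 (2012); arXiv:1012.3062.

\bibitem{Mo} C. Moore, \emph{Group extensions of $p$-adic and adelic linear groups}, Publ. Math. IH\'ES 35 (1968).

\bibitem{Sc} A. J. Scholl, \emph{Modular forms and de Rham cohomology; Atkin--Swinnerton-Dyer congruences}, Invent. Math. 79 (1985).

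\bibitem{Sel} A. Selberg, \emph{On the estimation of Fourier coefficients of modular forms}, Proc. Sympos. Pure Math. 8 (1965).

\bibitem{Ser} J.-P. Serre, \emph{Le probl\`eme des groupes de congruence pour $SL_2$}, Ann. of Math. 92 (1970).

\bibitem{Th} J. G. Thompson, \emph{Hecke operators and noncongruence subgroups} (with a letter from J.-P. Serre), in Group Theory (Singapore, 1987), de Gruyter, 1989.

\end{thebibliography}
\end{document}
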